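\documentclass[onecolumn,a4paper]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\Wd}{\mathcal{W}_2}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{From Gaussian Transport to the Exact Capacity\\ of Diamond Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ relays observe $L$ transmitters through a Gaussian channel with independent noises, and let each relay reach a common destination over a link of finite rate. Suppose that the relays' gain vectors are nonzero and that any $K-1$ of them span $\mathbb{R}^L$. We prove that compress-and-forward achieves the sum capacity exactly once every link rate exceeds a finite threshold, with arbitrary codebooks known to the relays. For $L=1$ this gives the capacity of the Gaussian diamond network with any number $K\ge2$ of relays and any nonzero gains. For $L>1$ it gives the sum capacity of the uplink cloud radio access network. The cut-set bound is not tight in this regime. The converse is a dimension-free information inequality, proved by using transport maps to embed an arbitrary code in a system with the second moments of the Gaussian scheme. The same inequality determines the capacity of the full-duplex Gaussian relay channel to first order in the reciprocal of the relay power.
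\end{abstract}

\section{Introduction}
Given $g_1,\dots,g_K\in\mathbb{R}^L$ and random vectors $X=(X_1,\dots,X_L)$ in $\mathbb{R}^n$, define
\begin{align}
Z_k:=g_k^\top X+N_k,\qquad k\in[K]:=\{1,\dots,K\},
\label{e_ch}
\end{align}
where the $N_k$ are standard Gaussian vectors, independent of each other and of $X$. Let $V_k$ be generated from $Z_k$ alone, possibly with private randomness, and put $s_k:=e^{-2I(Z_k;V_k|X)}$. Throughout, information is measured in nats and divided by $n$. One can read $s_k$ as the fraction of the $k$th signal-to-noise ratio that is lost in passing from $Z_k$ to $V_k$. To see why, let $X$ have i.i.d.\ $\mathcal{N}(0,P)$ coordinates and let $V_k$ be $Z_k$ plus white Gaussian noise. Then for each $A\subseteq[K]$ the information $I(X;V_A)$ equals
\begin{align}
F_A(s):=\frac12\ln\det\Big(I_L+P\sum_{k\in A}(1-s_k)g_kg_k^\top\Big).
\end{align}
Write $F:=F_{[K]}$ and $V:=(V_1,\dots,V_K)$. The subject of this paper is the inequality
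\begin{align}
I(X;V)\le F(s)
\label{e_goal}
\end{align}
for an \emph{arbitrary} $X$ with second-moment matrix $P$. For Gaussian $X$, this is the familiar converse of the CEO problem \cite{oohama,azcs}. In general it can fail: if $X$ is a codeword that every relay can decode, the decoded messages have $s_k\approx1$ and carry positive information.

The reason to want \eqref{e_goal} comes from relaying. Cover \cite{cover} asked how large a relay's link must be for the relay to be as useful as with an unlimited link. Wu, Barnes and \"Ozg\"ur \cite{wbo} showed that no finite rate suffices in the Gaussian case. Bai, Wu and \"Ozg\"ur \cite{bai} derived this from an information-constrained transport inequality, and El Gamal, Gohari and Nair \cite{egn} derived it with auxiliary random variables. Liu \cite{liu22,liu23} used minoration to settle the discrete problem and to extend the transport inequality to non-Gaussian measures. In the Gaussian case these bounds show that a finite link loses something, but they do not determine how much.

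The diamond network \cite{schein,sssk} poses the same question with several relays and no direct link. Relay $k$ observes $Z_k$ and sends a message of rate $C_k$ to the destination. With $L$ independent users of powers $P=\mathrm{diag}(P_1,\dots,P_L)$, it is the uplink of a cloud radio access network. Compress-and-forward with Gaussian codebooks and Gaussian quantization achieves the sum rate \cite{sssk,ssps,zhou,azcs}
\begin{align}
R_{\sf CF}:=\max_{r\in[0,\infty)^K}\ \min_{A\subseteq[K]}\Big\{F_A(e^{-2r})+\sum_{k\notin A}(C_k-r_k)\Big\},
\label{e_cf}
\end{align}
where $e^{-2r}$ is taken entrywise. This rate is known to be optimal if the codebooks are Gaussian and the relays are oblivious to them \cite{sssk,azcs}. Without those restrictions, schemes of this type are known to be optimal within an additive gap \cite{adt,nnc}. For a single user, the best converse we know of is that of Wu, \"Ozg\"ur, Peleg and Shamai \cite{wops}. The recent bound of G\"und\"uz, Liu and Liu \cite{gll} coincides with it on Gaussian channels.

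We work under the assumption
\begin{align}
\text{every $g_k$ is nonzero, and any $K-1$ of the $g_k$ span $\mathbb{R}^L$.}
\label{e_span}
\end{align}
It holds for generic gains when $K>L$, and for all nonzero gains when $L=1$ and $K\ge2$. We prove that \eqref{e_goal} holds whenever the $s_k$ lie below a constant that does not depend on $n$ (Theorem~\ref{thm_main}). It follows that
\begin{align}
C_{\sf sum}=R_{\sf CF}\qquad\text{whenever }\min_kC_k\ge C^*,
\label{e_result}
\end{align}
with $C^*<\infty$ depending only on the gains and powers (Theorem~\ref{thm_cap}). So above this threshold the relays gain nothing from knowing the codebooks. We are not aware of an earlier exact result for these networks in a regime where the cut-set bound is loose. For the full-duplex Gaussian relay channel, \eqref{e_goal} gives the exact leading term of the loss caused by finite relay power (Corollary~\ref{cor_fd}).

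The difficulty is that a good code is decodable from $V$, so given $V$ it looks nothing like a Gaussian vector. We therefore never estimate $X$ from all of $V$. We introduce auxiliary variables that make the $V_k$ conditionally independent in the Gaussian case, in the spirit of Ozarow \cite{ozarow} and Wagner and Anantharam \cite{wagner}. This leaves one term per relay, at a signal-to-noise ratio where a good code still looks Gaussian. As in Sato's bound \cite{sato}, we may couple the noises in any way that preserves the law of $(X,V)$. We do so by conditional transport to a Gaussian, a device taken from \cite{bai}. Any departure from Gaussianity then costs more in this coupling than it can gain in the single-relay terms.

\section{Preliminaries}
A \emph{tuple} is a finite list of square-integrable random vectors in $\mathbb{R}^n$. We write $\ip{A}{B}:=\frac1n\E[A\cdot B]$ and $\|A\|^2:=\ip AA$. The \emph{Gram matrix} of a tuple is the matrix of these inner products. Entropies, the divergence $\KL$, Fisher information and the squared Wasserstein distance $\Wd^2$ are all divided by $n$. A scalar Gaussian model is identified with $n$ independent copies of itself. The letter $G$, with any decoration, denotes a standard Gaussian vector or tuple. It is independent of everything else unless we construct it.

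The conditional entropy power is $\sN(Z|\cK):=e^{2h(Z|\cK)}/(2\pi e)$. In particular $s_k=\sN(Z_k|X,V_k)$. Suppose that $\sN(Z|\cK)>0$, and put
\begin{align}
\sN(u):=\sN(Z+\sqrt uG|\cK),\qquad D(u):=\sN(u)-\sN(0)-u.
\label{e_D}
\end{align}
By the entropy power inequality \cite{stam} and Costa's theorem \cite{costa}, $D$ is nonnegative and concave, hence nondecreasing. The conditional forms follow because $\sN(u)$ is a geometric mean. If $J(u)$ is the conditional Fisher information of $Z+\sqrt uG$, then de Bruijn's identity gives $D'=\sN J-1$. Therefore
\begin{align}
\|Z-\E[Z|\cK,Z+\sqrt vG]\|^2=v-v^2J(v)\le v-v^2/\sN(v).
\label{e_mmse}
\end{align}
Passing from two noisy copies of $Z$ to their weighted mean and their difference gives, for $u\ge0$ and $v>0$,
\begin{align}
\sN(Z+\sqrt uG'\,|\,\cK,Z+\sqrt vG)=(u+v)\,\sN\big(\tfrac{uv}{u+v}\big)\big/\sN(v).
\label{e_two}
\end{align}

The next lemma is the standard transport estimate behind Talagrand's inequality and the logarithmic Sobolev inequality \cite{talagrand,cordero}. Its first part is the case of unlimited information in \cite{bai,liu23}.

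\begin{lem}\label{lem_kr}
If $\sN(Y|\cK)>0$, there is a function $G$ of $(Y,\cK)$ that is standard Gaussian, independent of $\cK$, and satisfies $\ip YG\ge\sqrt{\sN(Y|\cK)}$. If moreover $Y=Z+B$ with $B\sim\mathcal{N}(0,\tau I)$ independent of $(Z,\cK)$, then $\ip BG\ge\tau/\sqrt{\sN(Y|\cK)}$.
\end{lem}
\begin{proof}
Let $G_i$ be the nondecreasing function of $Y_i$ that is standard normal given $(Y_1,\dots,Y_{i-1},\cK)$, and let $d_i$ be its derivative. Then $\frac1n\sum_i\E\ln d_i=-\frac12\ln\sN(Y|\cK)$. Gaussian integration by parts for monotone functions gives $\E[Y_iG_i]\ge\E[1/d_i]$ and $\E[B_iG_i]\ge\tau\E[d_i]$. Apply Jensen's inequality.
\end{proof}

We also need a known smoothing estimate (compare \cite{bgl}).

\begin{lem}\label{lem_smooth}
Let $O$ and $O^*$ be tuples, with $O^*$ centered Gaussian. The relative Fisher information of $O+G$ with respect to $O^*+G$ is at most $4\Wd^2(O,O^*)$.
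\end{lem}
\begin{proof}
Let $\phi_t$ be the relative score of $O+\sqrt tG$ with respect to $O^*+\sqrt tG$, along one Brownian path, and let $\Lambda$ be the covariance of $O^*$. For $t'<t$, Tweedie's formula shows that $\phi_t$ is $(\Lambda+tI)^{-1}(\Lambda+t'I)$ times a conditional expectation of $\phi_{t'}$. So $\|\phi_t\|$ is nonincreasing. The divergence has derivative $-\frac12\|\phi_t\|^2$, and at $t=\frac12$ it is at most $\Wd^2(O,O^*)$ by convexity. Integrate over $[\frac12,1]$.
\end{proof}

\section{Exponential Families}
Given $(X,V_k)$, the law of $Z_k$ is an exponential family with natural parameter $g_k^\top X$. This section bounds from below the information that such a family carries about its parameter. The bound is exact for Gaussians, and its error is linear in two measures of non-Gaussianity, with a small coefficient. The computation uses the I-MMSE relation \cite{gsv} along a Gaussian observation process, as in stability results for the logarithmic Sobolev inequality \cite{els}.

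\begin{lem}\label{lem_exp}
For each $\beta_0$ there are $\rho_0,c_0>0$ such that the following holds for $\rho\le\rho_0$. Let $\Theta$ and $Z$ be square integrable. Suppose that, given $(\Theta,\cO)$, the vector $Z$ has a density proportional to $e^{\Theta\cdot z}b(z,\cO)$, and that $0<\sN(Z|\Theta,\cO)\le\rho$. Suppose also that $\|\Theta-\beta Z-f\|^2=\beta$ for some $\beta\in[0,\beta_0]$ and some function $f$ of $\cO$. Define $D$ by \eqref{e_D} with $\cK=(\Theta,\cO)$, and put
\begin{align}
Z_u:=Z+u\Theta+\sqrt uG,\qquad
\Delta:=\sup_{0<u\le\sqrt\rho}\Big\|\E[\Theta|Z_u,\cO]-\frac{\beta Z_u+f}{1+u\beta}\Big\|^2.
\end{align}
Then
\begin{align}
I(\Theta;Z|\cO)\ge-\frac12\ln\big(1-\beta\sN(Z|\Theta,\cO)\big)-c_0\,\frac{D(\sqrt\rho)+\Delta}{\sqrt{\ln(1/\rho)}}.
\label{e_exp}
\end{align}
\end{lem}
\begin{proof}
If $D(\sqrt\rho)\ge\rho^{3/4}$, the right side of \eqref{e_exp} is negative and there is nothing to prove. Otherwise $\sN(u)\le2u+\rho^{3/4}$ on $[\rho,\sqrt\rho]$, so the integral of $1/\sN(u)$ over this interval is at least a constant times $\ln(1/\rho)$. The integral of $D'$ is at most $D(\sqrt\rho)$. We can therefore fix $u\in[\rho,\sqrt\rho]$ such that $N:=\sN(u)$ and $q:=D'(u)=NJ(u)-1$ satisfy
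\begin{align}
N\le3\sqrt\rho,\qquad Nq=O\big(D(\sqrt\rho)/\ln(1/\rho)\big).
\label{e_pigeon}
\end{align}

The joint density of $(Z,Z_u)$ given $(\Theta,\cO)$ is proportional to $e^{\Theta\cdot z_u}b(z,\cO)e^{-|z_u-z|^2/2u}$. Thus $Z_u$ is sufficient for $\Theta$, and it again has an exponential family density. By the Gaussian maximum entropy bound,
\begin{align}
I(\Theta;Z|\cO)=I(\Theta;Z_u|\cO)-I(\Theta;Z_u|Z,\cO)\ge I(\Theta;Z_u|\cO)-\tfrac12\ln(1+u\beta).
\label{e_leak}
\end{align}
Put $\beta':=\beta/(1+u\beta)$ and $f':=f/(1+u\beta)$, so that $\|\Theta-\beta'Z_u-f'\|^2=\beta'$. Write
\[
\E[\Theta|Z_u,\cO]=\beta'Z_u+f'+\zeta,\qquad R:=\Theta-\E[\Theta|Z_u,\cO].
\]
Then $\|\zeta\|^2\le\Delta$ and $\|R\|^2=\beta'-\|\zeta\|^2$.

Let $B_t$ be an independent Brownian motion, and define
\[
\xi_t:=tZ_u+B_t,\qquad A_t:=\E[Z_u|\Theta,\cO,\xi_t],\qquad \bar A_t:=\E[Z_u|\cO,\xi_t].
\]
Put $\Gamma_t:=N/(1+Nt)$, $\delta_t:=\|Z_u-A_t\|^2-\Gamma_t$ and $d_t:=\|A_t-\bar A_t\|^2$. The I-MMSE formula for differential entropy \cite{gsv} gives
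\begin{align}
\int_0^\infty\delta_t\,dt=0,\qquad\int_0^\infty d_t\,dt=2I(\Theta;Z_u|\cO).
\label{e_immse}
\end{align}
Let $\psi_t=\psi_0+B_t$ be the score of $Z_u$ given $(\Theta,\cO,\xi_t)$. It has conditional mean zero, $\ip{\psi_t}{Z_u}=-1$, and $\|\psi_t\|^2=J(u)+t$. Hence $e_t:=\psi_t+(Z_u-A_t)/\Gamma_t$ has conditional mean zero and satisfies
\[
\ip{e_t}{Z_u}=\delta_t/\Gamma_t,\qquad\Gamma_t^2\|e_t\|^2=\delta_t+\Gamma_t^2\,q/N.
\]
Since $\int\Gamma_t^2dt=N$, we obtain from \eqref{e_immse} that
\begin{align}
\int_0^\infty\Gamma_t^2\|e_t\|^2dt=q,\qquad\int_0^\infty|\delta_t|\,dt\le2q.
\label{e_stam}
\end{align}

The vector $R$ is orthogonal to every square-integrable function of $(Z_u,\cO,B_t)$. By the exponential form of the density, $\psi_t-\Theta$ is such a function, so $\ip{\psi_t}R=\|R\|^2$. Also $e_t$ is orthogonal to $\Theta$ and $f'$, so $\ip{e_t}R=-\beta'\delta_t/\Gamma_t-\ip{e_t}\zeta$. Therefore
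\[
\ip{A_t-\bar A_t}R=\ip{A_t-Z_u}R=\Gamma_t\|R\|^2+\beta'\delta_t+\Gamma_t\ip{e_t}\zeta.
\]
Now expand $\|A_t-\bar A_t-\Gamma_tR-\beta'\Gamma_t(Z_u-\bar A_t)\|^2\ge0$. Using $\ip{A_t-\bar A_t}{Z_u-\bar A_t}=d_t$ and $\|Z_u-\bar A_t\|^2=\Gamma_t+\delta_t+d_t$, we get
\[
(1-\beta'\Gamma_t)^2d_t\ge\beta'\Gamma_t^2(1-\beta'\Gamma_t)-\Gamma_t^2\|\zeta\|^2+\beta'\Gamma_t(2-\beta'\Gamma_t)\delta_t+2\Gamma_t^2\ip{e_t}\zeta.
\]
For small $\rho_0$ we have $\beta'\Gamma_t\le\frac12$. Divide by $(1-\beta'\Gamma_t)^2$ and integrate, using $d\Gamma_t=-\Gamma_t^2dt$, \eqref{e_stam} and the Cauchy--Schwarz inequality:
\[
2I(\Theta;Z_u|\cO)\ge-\ln(1-\beta'N)-4N\Delta-16\beta'Nq-8\sqrt{Nq\Delta}.
\]
Finally, $(1-\beta'N)(1+u\beta)=1-\beta(N-u)\le1-\beta\sN(0)$. The claim follows from \eqref{e_leak} and \eqref{e_pigeon}.
\end{proof}

\section{The Main Inequality}
In this section $X$ is any tuple with Gram matrix $P\succ0$. Its components need not be independent.

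\begin{rem}\label{rem_refine}
A finite-valued $V_k$ has $s_k>0$, and it can be refined to a finite-valued message with any prescribed parameter in $(0,s_k)$. To do so, append a sufficiently fine quantization of $Z_k$ with probability $p$, and vary $p$ continuously.
\end{rem}

\begin{thm}\label{thm_main}
Assume \eqref{e_span}. There is $s_0>0$, depending only on $P$ and $g_1,\dots,g_K$, such that the following hold for every $n$.
\begin{enumerate}
\item[(a)] If $s\in[0,s_0]^K$ and $\sN(Z_k|X,V_k)\ge s_k$ for all $k$, then $I(X;V)\le F(s)$.
\item[(b)] If the $V_k$ are finite-valued and $s_k=\sN(Z_k|X,V_k)\le s_0$ for all $k$, then for every $A\subseteq[K]$,
\begin{align}
I(X;V_A)-F_A(s)\le\tfrac12\big(F(s)-I(X;V)\big).
\label{e_main}
\end{align}
\end{enumerate}
\end{thm}

\begin{proof}
Taking $A=[K]$ in \eqref{e_main} gives $I(X;V)\le F(s)$. Part (a) follows: $I(X;V)$ is a supremum over finite quantizations of the $V_k$, quantizing increases the entropy powers, Remark~\ref{rem_refine} lowers them to $s_0$ if necessary, and $F$ is decreasing.

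We prove (b). Put $\rho:=\max_ks_k$, assumed small. Constants, including those hidden in $\lesssim$ and $O(\cdot)$, depend only on $P$ and the $g_k$.

The \emph{SNR matrix} of an observation $MX+\Lambda^{1/2}G$ is $M^\top\Lambda^{-1}M$. Let $S:=\sum_kg_kg_k^\top$. By \eqref{e_span} we can fix $\theta<1$ with $g_kg_k^\top\prec\theta S$ for all $k$. With $X^*\sim\mathcal{N}(0,P)$, we measure the non-Gaussianity of $X$ by
\begin{align}
w:=\Wd\big(X+(\theta S)^{-1/2}G,\ X^*+(\theta S)^{-1/2}G\big).
\end{align}
Fix a nonempty $A$ and an ordering of it, and relabel $A$ as $\{1,\dots,m\}$.

\medskip\noindent\emph{Step 1: a Gaussian model.}
The model depends on parameters $\tilde s_k\in[0,\rho]$, chosen at the end of this step. Let $M_k\sim\mathcal{N}(0,1-\tilde s_k)$ and $E_k\sim\mathcal{N}(0,\tilde s_k)$ be independent of each other and of $X^*$. Put
\[
V_k^*:=(1-\tilde s_k)g_k^\top X^*+M_k,\qquad N_k^*:=M_k+E_k,\qquad Z_k^*:=g_k^\top X^*+N_k^*.
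\]
Then $I(X^*;V_A^*)=F_A(\tilde s)$. The precision matrix of $V^*_A$ has off-diagonal entries $-Q_{jk}$, where
\[
Q_{jk}:=g_j^\top\Big(P^{-1}+\sum_{i\in A}(1-\tilde s_i)g_ig_i^\top\Big)^{-1}g_k\quad(j\ne k).
\]
Set $Q_{kk}:=0$. For a small constant $\kappa>0$, define $W_k^*:=(W_{kj}^*)_{j\in A}$ by
\begin{align}
W_{kj}^*:=V_k^*+\kappa Q_{kj}V_j^*+\nu_{kj}.
\end{align}
Here $\nu$ is centered Gaussian and independent of $(X^*,V_A^*)$, with $\Var\nu_{kj}=\kappa$ and $\E[\nu_{kj}\nu_{jk}]=\kappa^2Q_{jk}$ for $j\ne k$. All other covariances vanish. For $j\neq k$, the log-likelihood of $(W_{kj}^*,W_{jk}^*)$ is
\[
\frac{V_k^*W_{kj}^*+V_j^*W_{jk}^*}\kappa-\frac{V_k^{*2}+V_j^{*2}}{2\kappa}-Q_{jk}V_j^*V_k^*
\]
up to terms free of $V^*_A$. Its last term cancels the cross term in the log-density of $V^*_A$. Hence
\begin{align}
I(X^*;W^*|V_A^*)=0,\qquad h(V_A^*|W^*)=\sum_kh(V_k^*|W_k^*).
\label{e_tight}
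\end{align}
We realize $\nu_{kj}$ as $E_k+\kappa Q_{kj}E_j+\nu'_{kj}$, with $\nu'$ independent of $(X^*,M,E)$. This is possible when $\rho$ is small compared with $\kappa$. Then $W^*$ is a linear function of $(X^*,Z_A^*,\nu')$, so $V_k^*$ is conditionally independent of $X^*$, $W^*$ and the other pairs $(Z_j^*,V_j^*)$ given $Z_k^*$.

At $\tilde s=0$, the SNR matrix of $(Z_k^*,W_k^*)$ tends to $g_kg_k^\top$ as $\kappa\to0$. Fix $\kappa$ so small that, at $\tilde s=0$ and for every $A$,
\begin{align}
\text{$(X^*,Z^*_A,W^*)$ is nondegenerate,}\quad 1+\kappa<1/\theta,\quad\text{each $(Z_k^*,W_k^*)$ has SNR matrix $\prec\theta S$.}
\label{e_kappa}
\end{align}
All regression coefficients and residual variances used below are then continuous in $\tilde s$ near $0$.

Let $T_k^*:=(X^*,V_{\le k}^*,W_{\le k}^*)$. For $k<m$, split $W_k^*$ into
\[
W_k^{-*}:=(W_{kj}^*)_{j\le k},\qquad W_k^{+*}:=(W_{kj}^*)_{j>k}.
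\]
We call this the \emph{plain} version. The \emph{tilted} version differs only at $k=1$, where $W_1^{-*}$ is empty and $W_1^{+*}:=W_1^*$.

For $j>k$, let $U_{kj}^*$ be the standardized residual of $W_{kj}^*$ given $(T_{k-1}^*,W_k^{-*},V_k^*)$. We claim that these variables are independent for fixed $k$, and that for some coefficients $\varrho_{kj}$,
\begin{align}
\E[N_j^*|T_{j-1}^*]=\sum_{k<j}\varrho_{kj}U_{kj}^*.
\label{e_tri}
\end{align}
Put $\Psi_{ij}:=\kappa Q_{ij}M_j+\nu_{ij}$. Besides $X^*$, the conditioning variables are generated by $M_{\le k}$, by $(\nu_{ii'})_{i,i'\le k}$ (omitted for $k=1$ in the tilted version), and by $(\Psi_{ij})_{i<k<j}$. For distinct $j>k$, the sequences $(\Psi_{ij})_{i\le k}$ are independent of each other and of the first two groups. So $U_{kj}^*$ is the $k$th Gram--Schmidt vector of $\Psi_{1j},\Psi_{2j},\dots$. Among the corresponding generators of $T_{j-1}^*$, the noise $N_j^*$ is correlated only with $\Psi_{1j},\dots,\Psi_{j-1,j}$. This proves the claim.

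Given $(T_{k-1}^*,W_k^{-*})$, the list $W_k^{+*}$ is a linear Gaussian observation of $Z_k^*$. Extracting its sufficient statistic, we can write
\begin{align}
W_k^{+*}&=\alpha_kY_k^*+\ell_k(T_{k-1}^*,W_k^{-*})+\Xi_k^*,\qquad Y_k^*=Z_k^*+B_k^*,\label{e_split}\\
Y_k^*&=a_kV_k^*+\ell_k'(T_{k-1}^*,W_k^{-*})+\sigma_k\hat G_k^*.\label{e_innov}
\end{align}
Here $\ell_k,\ell_k'$ are linear, and $Y_k^*$ is linear in $(T_{k-1}^*,W_k^*)$. The Gaussians $B_k^*\sim\mathcal{N}(0,\tau_k)$ and $\Xi_k^*$ are independent of each other and of $(T_{k-1}^*,W_k^{-*},Z_k^*,V_k^*)$. The standard normal $\hat G_k^*$ is independent of $(T_{k-1}^*,W_k^{-*},V_k^*)$. We have $a_k\asymp1$, $\tau_k\asymp1$ and
\[
\sigma_k^2=\tau_k+p_k,\qquad p_k:=\Var(Z_k^*|T_{k-1}^*,W_k^{-*},V_k^*)\le\rho.
\]

Each of the lists $(T_{k-1}^*,W_k^*)$ and $(T_{k-1}^*,W_k^{-*})$ informs about $Z_k^*$ as much as $X^*$ together with one observation $Z_k^*+\sqrt vG$, for some $v\in(0,\infty]$. We have $v\lesssim1$ when the list contains $W_{kk}^*$. Let $u_0>0$ be a constant lower bound for all these $v$, over all $A$, orderings, versions and small $\tilde s$. Define $D_k$ by \eqref{e_D} for $Z_k$ given $(X,V_k)$, and set
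\begin{align}
\cE_k:=D_k(u_0),\qquad\cE:=\sum_{k\in[K]}\cE_k,\qquad\tilde s_k:=\frac{s_k}{1+\cE_k/u_0}.
\end{align}
Then $s_k-\tilde s_k\lesssim\rho\cE_k$. By concavity, $D_k(v)\le v\cE_k/u_0$ for $v\ge u_0$. So \eqref{e_two} gives
\begin{align}
\sN(Z_k|X,V_k,Z_k+\sqrt vG)=\frac{s_kv}{s_k+v+D_k(v)}\ge\frac{\tilde s_kv}{\tilde s_k+v},\qquad v\ge u_0.
\label{e_look}
\end{align}
The right side is the corresponding variance in the model. For $v=\infty$, \eqref{e_look} reads $s_k\ge\tilde s_k$.

\medskip\noindent\emph{Step 2: a coupling that imitates the model.}
We rebuild the relays one at a time. The list $\cX_k$ records the history, and $T_k$ is a function of it that plays the role of $T_k^*$. Start with $\cX_0:=T_0:=X$. For $k=1,\dots,m$, do the following.
\begin{enumerate}
\item[(i)] Given $\cX_{k-1}$, draw $(Z_k,W_k)$ from the model's conditional law of $(Z_k^*,W_k^*)$ given $T_{k-1}^*$, evaluated at $T_{k-1}$. Draw $V_k$ from $Z_k$ by the relay's own rule.
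\item[(ii)] If $k<m$, define $Y_k,B_k,\Xi_k$ by the model's linear formulas \eqref{e_split}. Let $\cK_k:=(\cX_{k-1},W_k^-,V_k)$, and let $G_k$ be given by Lemma~\ref{lem_kr} for $Y_k$ given $\cK_k$. With an independent $G_k'$, put
\[
\lambda_k:=\frac{\sigma_k}{\ip{Y_k}{G_k}},\qquad\eta_k:=1-\lambda_k^2,\qquad\hat G_k:=\lambda_kG_k+\sqrt{\eta_k}\,G_k'.
\]
Define $\hat V_k$ by solving \eqref{e_innov}, that is, $Y_k=a_k\hat V_k+\ell_k'(T_{k-1},W_k^-)+\sigma_k\hat G_k$. Set
\[
T_k:=(T_{k-1},\hat V_k,W_k),\qquad\cX_k:=(\cX_{k-1},V_k,W_k,G_k').
\]
\end{enumerate}
Define $U_{kj}$ from $T_k$ by the model's linear formulas. We check by induction on $k$ that $\lambda_k\le1$ and that:
\begin{enumerate}
\item[(I1)] $(T_{k-1},Z_k,W_k)$ has the same Gram matrix as in the model;
\item[(I2)] $(U_{ij})_{i<k\le j}$ are independent standard Gaussian vectors, independent of $(X,V_{<k})$.
\end{enumerate}
Both hold for $k=1$. Suppose that they hold for $k$.

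By \eqref{e_tri} and (I2), $N_k:=Z_k-g_k^\top X$ is standard Gaussian and independent of $(X,V_{<k})$. So $(X,V_{\le k})$ and $(X,Z_k,V_k)$ have their original laws. Next, consider the law of $Z_k$ given either $(\cX_{k-1},W_k)$ or $(\cX_{k-1},W_k^-)$. It is Gaussian with the model's variance. Its mean minus $g_k^\top X$ is jointly Gaussian with $N_k$, and this pair is independent of $X$. Since $V_k$ is drawn from $Z_k$ alone,
\begin{align}
\text{conditioning $Z_k$ on either list and $V_k$ amounts to conditioning it on $(X,V_k,Z_k+\sqrt vG)$,}
\label{e_equiv}
\end{align}
with the same $v$ as in the model. Now let $k<m$. By \eqref{e_look}, $\sN(Z_k|\cK_k)\ge p_k$. The entropy power inequality and Lemma~\ref{lem_kr} then give
\begin{align}
\ip{Y_k}{G_k}^2\ge\sN(Y_k|\cK_k)\ge\sigma_k^2,
\label{e_lam}
\end{align}
so $\lambda_k\le1$.

The vector $\hat G_k$ is standard Gaussian and independent of $(\cK_k,\Xi_k)$, and $\ip{Y_k}{\hat G_k}=\sigma_k$. Hence $T_k$ has the model's Gram matrix, which gives (I1) for $k+1$. The $U_{kj}$ are the standardized entries of $\alpha_k\sigma_k\hat G_k+\Xi_k$. This tuple has the same law as in the model and is independent of $\cK_k$. Also, $V_k$ depends on the past only through $X$ and $(U_{ik})_{i<k}$. This gives (I2) for $k+1$.

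We record two bounds on $\eta_k$. First, suppose that $W_k^-$ contains $W_{kk}$, so that $u_0\le v\lesssim1$ in \eqref{e_equiv}. By the Cauchy--Schwarz inequality and \eqref{e_mmse},
\[
\ip{Y_k}{G_k}^2\le\tau_k+\frac{s_kv}{s_k+v}+D_k(v)\le\sigma_k^2+(s_k-\tilde s_k)+D_k(v).
\]
Second, for $k=1$ in the tilted version we have $\tau_1\ge u_0$, and
\[
1+\tau_1\ge\ip{Y_1}{G_1}^2\ge s_1+\tau_1+D_1(\tau_1)\ge\sigma_1^2+\cE_1.
\]
Therefore
\begin{align}
\eta_1\gtrsim\cE_1\ \text{ in the tilted version},\qquad\eta_k\lesssim\cE_k\ \text{ in all other cases}.
\label{e_eta}
\end{align}
Put $\eta:=\sum_{k<m}\eta_k$.

\medskip\noindent\emph{Step 3: the coupling is close to the model.}
A superscript $0$ denotes a variable of the model in which $X^*$ has been replaced by $X$. We claim that for each $k<m$ the following holds with a large enough constant $c_1$. If $O$ is a linear function of $T_k$ with bounded coefficients, plus independent Gaussian noise with covariance $\succeq c_1\rho I$, then
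\begin{align}
\Wd^2(O,O^0)\lesssim\eta.
\label{e_close}
\end{align}
This is trivial for $k=0$. For $k\ge1$, let $G_k^\circ$ be given by Lemma~\ref{lem_kr} for $B_k$ given $(\cK_k,Y_k)$. It is independent of $T_k$. Define
\[
\tilde B_k:=\frac{\tau_k}{\sigma_k}\hat G_k+\frac{\sqrt{\tau_kp_k}}{\sigma_k}G_k^\circ,
\]
so that $\|\tilde B_k\|^2=\tau_k$. Write $\sN_Y:=\sN(Y_k|\cK_k)$. The chain rule gives $\sN(B_k|\cK_k,Y_k)=\tau_k\sN(Z_k|\cK_k)/\sN_Y\ge\tau_kp_k/\sN_Y$. By both parts of Lemma~\ref{lem_kr} and by \eqref{e_lam},
\[
\ip{B_k}{\tilde B_k}\ge\frac{\lambda_k\tau_k^2+\tau_kp_k}{\sigma_k\sqrt{\sN_Y}}\ge\frac{\lambda_k\tau_k\sigma_k}{\sqrt{\sN_Y}}\ge\lambda_k^2\tau_k.
\]
Hence $\|B_k-\tilde B_k\|^2\le2\tau_k\eta_k$.

Eliminating $\hat G_k$ shows that $\hat V_k$ is a linear function of $(T_{k-1},W_k,\tilde B_k)$ plus $O(\sqrt\rho)\,G_k^\circ$. Since $G_k^\circ$ is independent of $T_k$, we may realize part of the noise in $O$ as the multiple of $G_k^\circ$ that cancels this last term. Then replace $\tilde B_k$ by $B_k$, at a cost of $O(\sqrt{\eta_k})$ in $\Wd$. By (i), the result is a linear function of $T_{k-1}$ plus independent Gaussian noise with covariance $\succeq(c_1-O(1))\rho I$. The same manipulations apply to $O^0$, where $\tilde B_k^0=B_k^0$ exactly. So \eqref{e_close} follows by induction.

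Now let $A=[K]$. Apply \eqref{e_close} to $O:=(W_{kk})_k+\sqrt{c_1\rho}\,G$. By \eqref{e_kappa}, the SNR matrix of $O^0$ is $\succeq\theta S$. So $X+(\theta S)^{-1/2}G$ can be obtained from $O^0$ by a bounded linear map and added noise, and $w\lesssim\Wd(O^0,O^*)$. Talagrand's inequality \cite{talagrand} gives $\Wd^2(O,O^*)\le\Wd^2(W,W^*)\lesssim\KL(W\|W^*)$. Thus
\begin{align}
w^2\lesssim\KL(W\|W^*)+\eta\qquad\text{when }A=[K].
\label{e_w}
\end{align}

\medskip\noindent\emph{Step 4: one relay at a time.}
Put $\epsilon:=1/\sqrt{\ln(1/\rho)}$. We show that
\begin{align}
I(\cX_{k-1};V_k|W_k)\le I(T_{k-1}^*;V_k^*|W_k^*)+O(\epsilon)(\cE_k+w^2+\eta).
\label{e_single}
\end{align}
The left side equals $I(\cX_{k-1};Z_k|W_k)-I(\cX_{k-1};Z_k|W_k,V_k)$, and the same identity holds in the model. By (I1) and the maximum entropy bound, the first term is at most its model value.

For the second term, write the density of $(Z_k,W_k)$ given $\cX_{k-1}$ as a multiple of
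\[
\exp\big(\Theta\cdot z+\Theta'\cdot\omega-\chi(z,\omega)\big),
\]
where $\chi$ is a fixed quadratic form and $\Theta,\Theta'$ are linear in $T_{k-1}$. With $\cO:=(W_k,V_k)$, the law of $Z_k$ given $(\cX_{k-1},\cO)$ has the form required in Lemma~\ref{lem_exp}, and the second term equals $I(\Theta;Z_k|\cO)$.

In the model, put $\beta:=\Var(\Theta^*|Z_k^*,W_k^*)\lesssim1$. In an exponential family the derivative of the mean is the variance. So the regression coefficient of $\Theta^*$ on $Z_k^*$ given $\cO^*$ is $\beta$, and that of $Z_k^*$ on $\Theta^*$ is $\Var(Z_k^*|\Theta^*,\cO^*)$. Consequently
\[
I(\Theta^*;Z_k^*|\cO^*)=-\tfrac12\ln\big(1-\beta\Var(Z_k^*|\Theta^*,\cO^*)\big).
\]
By (I1), $\|\Theta-\beta Z_k-f\|^2=\beta$ for a linear function $f$ of $W_k$. By \eqref{e_look} and \eqref{e_equiv},
\[
\Var(Z_k^*|\Theta^*,\cO^*)\le\sN(Z_k|\Theta,\cO)\le\rho.
\]
It remains to bound the two error terms in Lemma~\ref{lem_exp}.

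By \eqref{e_two} and \eqref{e_equiv}, at $u=\sqrt\rho\le u_0\le v$,
\[
D(u)=\frac{(u+v)D_k(\frac{uv}{u+v})-uD_k(v)}{s_k+v+D_k(v)}\le2\cE_k.
\]

For $\Delta$, let $u\le\sqrt\rho$ and $O:=(Z_k+u\Theta+\sqrt uG,\ W_k)$. This is a linear function of $T_{k-1}$ plus independent Gaussian noise with uniformly positive covariance, and its natural parameter is still $(\Theta,\Theta')$. Given $O$, the message $V_k$ carries no further information about $\Theta$. By Tweedie's formula, the vector whose norm appears in $\Delta$ is the first component of the relative score of $O$ with respect to $O^*$.

Let $O_-$ be $O$ with a small constant fraction of its noise covariance removed. By \eqref{e_kappa} and continuity, this fraction can be chosen so that $O_-^0$ has SNR matrix $\preceq\theta S$. Then $O_-^0$ can be obtained from $X+(\theta S)^{-1/2}G$ by a bounded linear map and added noise, so $\Wd(O_-^0,O_-^*)\lesssim w$. Lemma~\ref{lem_smooth}, after a linear change of variables, and \eqref{e_close} give
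\[
\Delta\lesssim\sup_u\Wd^2(O_-,O_-^*)\lesssim\eta+w^2.
\]
Lemma~\ref{lem_exp} now yields \eqref{e_single}.

\medskip\noindent\emph{Step 5: conclusion.}
We bound $I(X;V_A)\le I(X;V_A,W)$ by writing the latter as a difference of joint entropies. In the first, use $H(V_A|W)\le\sum_kH(V_k|W_k)$. In the second, condition on the $G_k'$ and use the chain rule. This gives
\begin{align}
I(X;V_A)\le h(W)-\sum_kh(W_k|\cX_{k-1})+\sum_kI(\cX_{k-1};V_k|W_k)-I(G_1';V_A,W|X),
\label{e_chain}
\end{align}
where the last term is absent if $m=1$. By \eqref{e_tight}, in the model the first three terms add up to exactly $F_A(\tilde s)$.

In our coupling, $h(W_k|\cX_{k-1})$ has its model value, and $h(W)=h(W^*)-\KL(W\|W^*)$ by (I1). Also $F_A(\tilde s)\le F_A(s)+O(\rho)\cE$. With \eqref{e_single}, we obtain
\begin{align}
I(X;V_A)-F_A(s)\le-\KL(W\|W^*)-I(G_1';V_A,W|X)+O(\epsilon)(\cE+w^2+\eta).
\label{e_master}
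\end{align}
In the plain version $\eta\lesssim\cE$ by \eqref{e_eta}. So for every $A$,
\begin{align}
I(X;V_A)-F_A(s)\le O(\epsilon)(\cE+w^2).
\label{e_plain}
\end{align}

Now take $A=[K]$ and the tilted version. Put first a relay with the largest $\cE_k$. Put second a relay for which $Q_{12}\ne0$ at $\tilde s=0$. Such a relay exists: otherwise $(P^{-1}+S)^{-1}g_1$ would be orthogonal to $g_2,\dots,g_K$, contradicting \eqref{e_span}.

Given $\cX_1$, the vector $W_{22}$ is Gaussian with bounded variance. Its mean is a linear function of $(X,W_1)$ plus $c_2\hat G_1$. At $\tilde s=0$, the regression of $W_{22}^*$ on $T_1^*$ is a linear function of $X^*$ plus a nonzero multiple of $W_{12}^*-V_1^*$. So $c_2\ne0$ there, and $|c_2|\gtrsim1$ by continuity. Since $G_1$ is a function of $(X,V_1,W_1)$,
\[
I(G_1';V,W|X)\ge I(G_1';W_{22}|X,V_1,W_1)\gtrsim\eta_1.
\]
By \eqref{e_eta} we have $\cE+\eta\lesssim\eta_1$. By \eqref{e_w} it follows that $\cE+w^2+\eta\lesssim\KL(W\|W^*)+\eta_1$. For small $\epsilon$, \eqref{e_master} therefore gives
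\begin{align}
F(s)-I(X;V)\gtrsim\cE+w^2.
\label{e_slack}
\end{align}
Since $\epsilon\to0$ as $\rho\to0$, \eqref{e_plain} and \eqref{e_slack} imply \eqref{e_main} when $s_0$ is small enough. The case $A=\emptyset$ follows from \eqref{e_slack} alone.
\end{proof}

\section{Diamond Networks}
User $\ell$ maps its message to a codeword $X_\ell\in\mathbb{R}^n$ with $\|X_\ell\|^2\le P_\ell$, where $P_\ell>0$. The messages are independent and uniform. Relay $k$ maps $Z_k$ in \eqref{e_ch} to $V_k\in\{1,\dots,\lfloor e^{nC_k}\rfloor\}$, and the destination decodes all messages from $V$. Let $C_{\sf sum}$ be the supremum of the sum rates achievable with vanishing average error probability, and let $P=\mathrm{diag}(P_1,\dots,P_L)$.

\begin{thm}\label{thm_cap}
Assume \eqref{e_span}. There is $C^*<\infty$, depending only on $P$ and the $g_k$, such that $C_{\sf sum}=R_{\sf CF}$ whenever $C_k\ge C^*$ for all $k$.
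\end{thm}
\begin{proof}
The rate \eqref{e_cf} is achievable \cite{sssk,ssps,zhou,azcs}. For the converse, we may center the codewords, since the relays can add the means back. We then append $L$ symbols, in the $\ell$th of which user $\ell$ sends a constant that uses up its remaining energy. This changes the rates by $o(1)$ and makes the Gram matrix of $X$ exactly $P$. By Fano's inequality, it suffices to prove $I(X;V)\le R_{\sf CF}$.

Let $r_k:=I(Z_k;V_k|X)\le C_k$. The $V_k$ are independent given $X$, so for every $A$,
\begin{align}
I(X;V)\le I(X;V_A)+\sum_{k\notin A}(C_k-r_k).
\label{e_cut}
\end{align}
Choose a large $r_0\ge F(0)$ with $e^{-2r_0}\le s_0$, and put $C^*:=r_0+F(0)$. Using Remark~\ref{rem_refine}, refine each $V_k$ to a message $\bar V_k$ whose parameter is $\bar r_k:=\max(r_k,r_0)$. Put $s:=e^{-2\bar r}$ and $\delta:=F(s)-I(X;\bar V)$. By Theorem~\ref{thm_main}, $0\le\delta\le F(0)$.

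Inequality \eqref{e_cut} remains true with $\bar V_A$ and $\bar r_k$ on the right side. This is clear if no relay outside $A$ was refined. Otherwise the sum alone is at least $C^*-r_0=F(0)\ge I(X;V)$. By \eqref{e_main},
\begin{align}
I(X;V)\le F_A(s)+\frac\delta2+\sum_{k\notin A}(C_k-\bar r_k),\qquad I(X;V)\le F(s)-\delta.
\label{e_cuts}
\end{align}
Now set $r_k':=\bar r_k-\delta\ge0$. Each $F_A$ is Lipschitz on $[0,1]^K$, and
\[
0\le e^{-2r_k'}-s_k\le2e^{2F(0)-2r_0}\,\delta.
\]
So $F_A(e^{-2r'})\ge F_A(s)-\delta/2$ once $r_0$ is large enough. For $A\ne[K]$, passing from $\bar r$ to $r'$ increases the sum in \eqref{e_cuts} by at least $\delta$. For $A=[K]$, use the second inequality in \eqref{e_cuts}. In both cases,
\[
I(X;V)\le F_A(e^{-2r'})+\sum_{k\notin A}(C_k-r_k').
\]
Hence $I(X;V)\le R_{\sf CF}$.
\end{proof}

\begin{cor}
Consider one user and two relays, each with signal-to-noise ratio $\gamma>0$ and link rate $C_0$. For all sufficiently large $C_0$, the capacity is
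\begin{align}
\ln\Big(\sqrt{1+2\gamma+\gamma^2e^{-4C_0}}-\gamma e^{-2C_0}\Big).
\end{align}
\end{cor}
\begin{proof}
The minimum in \eqref{e_cf} is concave and symmetric in $r$, so we may take $r_1=r_2=r$. The expression in braces is then concave in $|A|$, so only $A=\emptyset$ and $A=\{1,2\}$ matter. Solve $R=2(C_0-r)=\frac12\ln(1+2\gamma(1-e^{-2r}))$ for $R$.
\end{proof}

\begin{rem}
Some threshold is necessary. If $L=1$ and $0<\sum_kC_k\le\min_k\frac12\ln(1+Pg_k^2)$, every relay can decode, and the capacity is $\sum_kC_k>R_{\sf CF}$. We have not computed a numerical value of $C^*$, and the proof would give a large one. The capacity at intermediate link rates, the full capacity region for $L>1$, and the case $K\le L$ are not determined here.
\end{rem}

\section{The Full-Duplex Relay Channel}
The classical Gaussian relay channel \cite{ceg} is
\[
Y_{\sf r}=\sqrt{S_{12}}\,X+N_{\sf r},\qquad Y=\sqrt{S_{13}}\,X+\sqrt{S_{23}}\,X_{\sf r}+N.
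\]
The noises are independent and standard, $\|X\|,\|X_{\sf r}\|\le1$, and the $i$th symbol of $X_{\sf r}$ is a function of the first $i-1$ symbols of $Y_{\sf r}$. For large $S_{23}$ the cut-set bound equals $\frac12\ln(1+S_{12}+S_{13})$, and by \cite{egn} it is not attained. Theorem~\ref{thm_main} identifies the gap to first order.

\begin{cor}\label{cor_fd}
Fix $S_{12},S_{13}>0$. As $S_{23}\to\infty$, the capacity is
\begin{align}
\frac12\ln(1+S_{12}+S_{13})-\frac{S_{12}+o(1)}{2S_{23}}.
\end{align}
\end{cor}
\begin{proof}
Compress-and-forward \cite{ceg} achieves
\[
\tfrac12\ln(1+S_{12}+S_{13})-\tfrac12\ln\Big(1+\frac{S_{12}}{1+S_{13}+S_{23}}\Big).
\]
For the converse, append a symbol so that $\|X\|=1$. Fix $\alpha\in(0,1)$ and split $Y=Y'+Y''$, where
\[
Y'=(1-\alpha)\sqrt{S_{13}}\,X+\sqrt{S_{23}}\,X_{\sf r}+N',\qquad Y''=\alpha\sqrt{S_{13}}\,X+N'',
\]
and the independent noises $N',N''$ have variances $1-\alpha$ and $\alpha$. Put $b:=S_{12}+(1-\alpha)S_{13}$ and
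\[
Z_1:=b^{-1/2}\big(\sqrt{S_{12}}\,Y_{\sf r}+\sqrt{S_{13}}\,(Y'-\sqrt{S_{23}}X_{\sf r})\big),\qquad Z_2:=Y''/\sqrt\alpha.
\]
These have the form \eqref{e_ch} with $g_1^2=b$ and $g_2^2=\alpha S_{13}$. Since $Z_1$ is sufficient for $X$ given $(Y_{\sf r},Y')$, we may take $V_1:=Y'$ and $V_2:=Z_2$.

For fixed $Y'$, causality makes the map $Y_{\sf r}\mapsto Z_1$ triangular with constant diagonal $\sqrt{S_{12}/b}$. Hence
\[
\sN(Z_1|X,V_1)=\frac{S_{12}}b\,e^{-2I(Y_{\sf r};Y'|X)}.
\]
Moreover,
\[
I(Y_{\sf r};Y'|X)=h(Y'|X)-h(N')\le h(Y)-I(X;Y)-h(N').
\]
With $\Sigma:=1+(\sqrt{S_{13}}+\sqrt{S_{23}})^2\ge\|Y\|^2$, this gives
\[
\sN(Z_1|X,V_1)\ge s_1:=\frac{(1-\alpha)S_{12}}{b\,\Sigma}\,e^{2I(X;Y)}.
\]
Since $e^{2I(X;Y)}\le1+S_{12}+S_{13}$, we have $s_1\le s_0$ for large $S_{23}$. Theorem~\ref{thm_main}(a) with $s_2=0$ then gives $e^{2I(X;Y)}\le1+S_{12}+S_{13}-bs_1$. Equivalently,
\[
I(X;Y)\le\tfrac12\ln(1+S_{12}+S_{13})-\tfrac12\ln\big(1+(1-\alpha)S_{12}/\Sigma\big).
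\]
Apply Fano's inequality, let $S_{23}\to\infty$, and then let $\alpha\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{oohama} Y. Oohama, ``Rate-distortion theory for Gaussian multiterminal source coding systems with several side informations at the decoder,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, 2005.
\bibitem{azcs} I. Estella Aguerri, A. Zaidi, G. Caire, and S. Shamai, ``On the capacity of cloud radio access networks with oblivious relaying,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, 2019.
\bibitem{cover} T. M. Cover, ``The capacity of the relay channel,'' in \emph{Open Problems in Communication and Computation}. Springer, 1987.
\bibitem{wbo} X. Wu, L. P. Barnes, and A. \"Ozg\"ur, ``\,`The capacity of the relay channel': Solution to Cover's problem in the Gaussian case,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, 2019.
\bibitem{bai} Y. Bai, X. Wu, and A. \"Ozg\"ur, ``Information constrained optimal transport: From Talagrand, to Marton, to Cover,'' \emph{IEEE Trans. Inf. Theory}, vol.~69, 2023.
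\bibitem{egn} A. El Gamal, A. Gohari, and C. Nair, ``A strengthened cutset upper bound on the capacity of the relay channel and applications,'' \emph{IEEE Trans. Inf. Theory}, vol.~68, 2022.
\bibitem{liu22} J. Liu, ``Minoration via mixed volumes and Cover's problem for general channels,'' \emph{Probab. Theory Related Fields}, vol.~183, 2022.
\bibitem{liu23} J. Liu, ``From soft-minoration to information-constrained optimal transport and spiked tensor models,'' in \emph{Proc. IEEE ISIT}, 2023.
\bibitem{schein} B. Schein and R. Gallager, ``The Gaussian parallel relay network,'' in \emph{Proc. IEEE ISIT}, 2000.
\bibitem{sssk} A. Sanderovich, S. Shamai, Y. Steinberg, and G. Kramer, ``Communication via decentralized processing,'' \emph{IEEE Trans. Inf. Theory}, vol.~54, 2008.
\bibitem{ssps} A. Sanderovich, O. Somekh, H. V. Poor, and S. Shamai, ``Uplink macro diversity of limited backhaul cellular network,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, 2009.
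\bibitem{zhou} Y. Zhou, Y. Xu, W. Yu, and J. Chen, ``On the optimal fronthaul compression and decoding strategies for uplink cloud radio access networks,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, 2016.
\bibitem{adt} A. S. Avestimehr, S. N. Diggavi, and D. N. C. Tse, ``Wireless network information flow: A deterministic approach,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, 2011.
\bibitem{nnc} S. H. Lim, Y.-H. Kim, A. El Gamal, and S.-Y. Chung, ``Noisy network coding,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, 2011.
\bibitem{wops} X. Wu, A. \"Ozg\"ur, M. Peleg, and S. Shamai, ``New upper bounds on the capacity of primitive diamond relay channels,'' in \emph{Proc. IEEE ITW}, 2019.
\bibitem{gll} D. G\"und\"uz, Y. Liu, and Y. Liu, ``An improved upper bound on the capacity of the primitive diamond relay channel,'' arXiv:2610.12034, 2026.
\bibitem{ozarow} L. Ozarow, ``On a source-coding problem with two channels and three receivers,'' \emph{Bell Syst. Tech. J.}, vol.~59, 1980.
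\bibitem{wagner} A. B. Wagner and V. Anantharam, ``An improved outer bound for multiterminal source coding,'' \emph{IEEE Trans. Inf. Theory}, vol.~54, 2008.
\bibitem{sato} H. Sato, ``An outer bound to the capacity region of broadcast channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~24, 1978.
\bibitem{stam} A. J. Stam, ``Some inequalities satisfied by the quantities of information of Fisher and Shannon,'' \emph{Inform. Control}, vol.~2, 1959.
\bibitem{costa} M. H. M. Costa, ``A new entropy power inequality,'' \emph{IEEE Trans. Inf. Theory}, vol.~31, 1985.
\bibitem{talagrand} M. Talagrand, ``Transportation cost for Gaussian and other product measures,'' \emph{Geom. Funct. Anal.}, vol.~6, 1996.
\bibitem{cordero} D. Cordero-Erausquin, ``Some applications of mass transport to Gaussian-type inequalities,'' \emph{Arch. Ration. Mech. Anal.}, vol.~161, 2002.
\bibitem{bgl} S. G. Bobkov, I. Gentil, and M. Ledoux, ``Hypercontractivity of Hamilton--Jacobi equations,'' \emph{J. Math. Pures Appl.}, vol.~80, 2001.
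\bibitem{gsv} D. Guo, S. Shamai, and S. Verd\'u, ``Mutual information and minimum mean-square error in Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, 2005.
\bibitem{els} R. Eldan, J. Lehec, and Y. Shenfeld, ``Stability of the logarithmic Sobolev inequality via the F\"ollmer process,'' \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, vol.~56, 2020.
\bibitem{ceg} T. M. Cover and A. El Gamal, ``Capacity theorems for the relay channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~25, 1979.
\end{thebibliography}

\end{document}
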